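# Secure Broadcasting over Rayleigh Fading Channels Known Only to the Receivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a sender with $M$ antennas, $K$ receivers with $N$ antennas each, and fast Rayleigh fading that the sender does not observe. The receivers have arbitrary average gains. We determine the capacity region for all $K$, $M$, $N$ and all powers: superposition of isotropic Gaussian codebooks is optimal. To our knowledge the region was open even for two single-antenna receivers. We then add an eavesdropper with $N$ antennas. The secrecy capacity region is determined for all antenna numbers when the strongest receiver's message is confidential, and for any number of confidential messages when $\min(M,N)=1$. The converses follow from a new entropy power inequality for multi-antenna Rayleigh fading.

## I. Introduction

A wireless transmitter that serves many subscribers often knows their average signal strengths but cannot follow the fast variations of their channels. For an eavesdropper, who sends no feedback, this is the normal situation. We ask which rates, public or confidential, such a transmitter can support.

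Secure transmission over noisy channels was formulated by Wyner [1] and by Csiszár and Körner [2]. Khisti, Tchamkerten and Wornell [3] extended it to several receivers and to fading. They obtained exact results for reversely degraded parallel channels. Under fast fading, where the eavesdropper's gain is hidden from the sender, they obtained bounds, and they closed by asking about multiple antennas.

The difficulty caused by a hidden, rapidly varying gain is present even without secrecy. Bergmans' converse [4] for the Gaussian broadcast channel uses the entropy power inequality to compare two receivers. That inequality applies to one fading state at a time, and different states single out different Gaussian inputs. Consequently the capacity region of the fading broadcast channel with channel state information (CSI) only at the receivers has been a long-standing open problem [5], [6].

In the present work we prove the missing inequality for Rayleigh fading. Assign to an arbitrary input the power that an isotropic Gaussian input would need to convey the same mutual information. We show that this equivalent power cannot increase with the average gain of the channel. Capacity regions then follow by Bergmans' argument.

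Among related works, Tse and Yates [6] found the two-user single-antenna region to within a constant gap. Tuninetti and Shamai [5] and Jafarian and Vishwanath [7] gave bounds and partial characterizations, the latter using Costa's entropy power inequality. Abbe and Zheng [8] showed that Gaussian inputs are suboptimal for some fading laws, even on degraded channels, so a converse must use the particular law. For multiple antennas, outer bounds and degrees of freedom appear in [9], [10]. The secrecy capacity for one Rayleigh-faded receiver is found in [11], [12], and the multi-receiver secrecy region without fading in [13].

Our proof starts from the relation between mutual information and minimum mean-square error (MMSE) [14], and from the single-crossing property of the MMSE [15], which was used for non-fading converses in [13], [15]. When $\min(M,N)=1$, these tools and a likelihood-ratio comparison suffice. The main work is for $\min(M,N)\ge2$, where the channel eigenvalues are dependent and their marginal density oscillates.

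We use the following notation. Logarithms are natural, $X^n=(X(1),\dots,X(n))$, and $H^*$ is the conjugate transpose of $H$. The index $k$ refers to receivers and the subscript $e$ to the eavesdropper. "Increasing" and "decreasing" are meant in the weak sense.

## II. Fading Channels: Model

The input is $X(t)\in\mathbb C^M$ and the outputs are
$$
Y_k(t)=\sqrt{a_k}\,H_k(t)X(t)+Z_k(t),\qquad k\in\{1,\dots,K,e\}.
$$
The $N\times M$ matrices $H_k(t)$ and the noise vectors $Z_k(t)$ have i.i.d. $\mathcal{CN}(0,1)$ entries, independent over time and terminals. Each terminal knows its own matrices. The sender knows only the average gains $a_1\ge\dots\ge a_K>0$ and $a_e>0$.

The first $J$ messages are confidential, where $0\le J\le K$. If $J\ge1$ we assume $a_J>a_e$, since a receiver no stronger than the eavesdropper has zero secrecy rate.

**Definition 1.** A length $n$ code maps independent uniform messages $W_1,\dots,W_K$ of rates $R_1,\dots,R_K$, possibly at random, to $X^n$ with $\frac1n\sum_tE\|X(t)\|^2\le P$. Receiver $k$ estimates $W_k$ from $(Y_k^n,H_k^n)$. A rate tuple is achievable if, for every $\varepsilon>0$, there are arbitrarily long codes whose error probabilities are at most $\varepsilon$ and which satisfy
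$$
\frac1n I\big(W_k;Y_e^n,H_e^n\mid W_j,\ j\ne k\big)\le\varepsilon,\qquad k=1,\dots,J. \tag{1}
$$
The capacity region is the closure of the set of achievable tuples.

**Remark 1.** Condition (1) is the secrecy criterion of [3]. The case $J=0$ is the ordinary fading broadcast channel.

## III. Fading Channels: Independent Messages

### A. Main Results

Let $H$ be distributed as $H_k(t)$, and put
$$
\varphi(x)=E\log\det(I+xHH^*),\qquad
\psi_k(\sigma)=\begin{cases}\varphi(a_k\sigma)-\varphi(a_e\sigma),&k\le J,\\ \varphi(a_k\sigma),&k>J.\end{cases}
$$
For $a>b\ge0$, the function $\sigma\mapsto\varphi(a\sigma)-\varphi(b\sigma)$ is continuous and strictly increasing.

**Theorem 1.** Suppose that $J\le1$ or that $\min(M,N)=1$. The capacity region is the set of nonnegative tuples satisfying
$$
R_k\le\psi_k(\sigma_k)-\psi_k(\sigma_{k-1}),\qquad k=1,\dots,K, \tag{2}
$$
for some $0=\sigma_0\le\sigma_1\le\dots\le\sigma_K=P/M$.

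**Corollary 1 (No eavesdropper).** For all $K$, $M$ and $N$, the capacity region of the Rayleigh fading broadcast channel with CSI only at the receivers is given by
$$
R_k\le E\log\frac{\det(I+a_k\sigma_kHH^*)}{\det(I+a_k\sigma_{k-1}HH^*)},\qquad k=1,\dots,K,
$$
with $\sigma_0,\dots,\sigma_K$ as in Theorem 1.

**Remark 2.** Take $K=2$, $J=1$ and $a_e=a_2<a_1$. Receiver 1 can also decode $W_2$, so Theorem 1 gives the region of the broadcast channel with one common and one confidential message [2], for all $M$ and $N$.

To state the inequality behind the converse, let $(U,X^n)$ be any pair independent of the fading and noise, with $E\|X(t)\|^2<\infty$. Let $Y_a^n$ be the output of a channel with average gain $a$, and define the *information profile*
$$
\Phi(a)=\frac1nI(X^n;Y_a^n\mid U,H^n).
$$
An input with i.i.d. $\mathcal{CN}(0,\sigma)$ entries, independent of $U$, has profile $\varphi(a\sigma)$.

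**Theorem 2.** Let $0<b\le a$ and $\sigma\ge0$.

(a) For all $M$ and $N$, if $\Phi(b)\le\varphi(b\sigma)$, then $\Phi(a)\le\varphi(a\sigma)$.

(b) Let $\min(M,N)=1$ and $0<b_0<b$. If $\Phi(b)-\Phi(b_0)\le\varphi(b\sigma)-\varphi(b_0\sigma)$, then $\Phi(a)-\Phi(b_0)\le\varphi(a\sigma)-\varphi(b_0\sigma)$.

Theorem 2 is proved in Section IV.

### B. Upper Bound

Define the equivalent power $\bar\sigma(a)$ by $\Phi(a)=\varphi(a\bar\sigma(a))$. Theorem 2(a) says that $\bar\sigma$ is decreasing.

**Lemma 1.** If $\Phi(a)\le\varphi(a\sigma)$ and $0<b\le a$, then
$$
\Phi(a)-\Phi(b)\le\varphi(a\sigma)-\varphi(b\sigma).
$$

*Proof.* Put $\sigma'=\min\{\sigma,\bar\sigma(b)\}$, so that $\bar\sigma(a)\le\sigma'\le\bar\sigma(b)$. The left side is at most $\varphi(a\sigma')-\varphi(b\sigma')$. This expression increases with $\sigma'$, and $\sigma'\le\sigma$. ∎

Consider a code as in Definition 1. For $k=0,\dots,K$, let $\Phi_k$ be the profile of its input with $U=(W_{k+1},\dots,W_K)$. The chain rule gives
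$$
\Phi_k(a)-\Phi_{k-1}(a)=\frac1nI(W_k;Y_a^n\mid W_{k+1},\dots,W_K,H^n).
$$
At $a=a_k$ this is at least $R_k-\varepsilon'$ by Fano's inequality, where $\varepsilon'\to0$ as $\varepsilon\to0$ and $n\to\infty$. At $a=a_e$ and for $k\le J$, it is at most $\varepsilon$, by (1) and the independence of the messages.

For a profile $\Phi$, write $\Psi_k(\Phi)=\Phi(a_k)-\Phi(a_e)$ if $k\le J$, and $\Psi_k(\Phi)=\Phi(a_k)$ otherwise. We have shown that
$$
R_k\le\Psi_k(\Phi_k)-\Psi_k(\Phi_{k-1})+\varepsilon+\varepsilon'. \tag{3}
$$

Under the power constraint, the isotropic Gaussian input maximizes mutual information [16]. Thus every $\Phi_j(a)$ is at most $\varphi(aP/M)$. Profiles are increasing, so Lemma 1 gives
$$
0\le\Psi_k(\Phi_j)\le\psi_k(P/M)\qquad\text{for all }j,k. \tag{4}
$$
We may therefore set $\sigma_K=P/M$ and define $\sigma_0,\dots,\sigma_{K-1}\in[0,P/M]$ by
$$
\psi_k(\sigma_{k-1})=\Psi_k(\Phi_{k-1}),\qquad k=1,\dots,K. \tag{5}
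$$

We claim that $\Psi_k(\Phi_k)\le\psi_k(\sigma_k)$ for $k=1,\dots,K$.

- For $k=K$, this is (4).
- For $J\le k<K$, equation (5) says that $\Phi_k(a_{k+1})=\varphi(a_{k+1}\sigma_k)$. Theorem 2(a) gives $\Phi_k(a_k)\le\varphi(a_k\sigma_k)$. This is the claim if $k>J$, and the claim follows from Lemma 1 if $k=J$.
- For $1\le k<J$, we have $J\ge2$ and hence $\min(M,N)=1$. Apply Theorem 2(b) to (5), with $(b_0,b,a)=(a_e,a_{k+1},a_k)$.

Substituting in (3),
$$
R_k\le\psi_k(\sigma_k)-\psi_k(\sigma_{k-1})+\varepsilon+\varepsilon'.
$$
Let $\varepsilon\to0$ and $n\to\infty$ along a sequence on which every $\sigma_k$ converges. The limits satisfy (2). They are ordered, because $R_k\ge0$ and $\psi_k$ is strictly increasing. Replacing $\sigma_0$ by $0$ only relaxes (2). This proves the converse.

### C. Achievability Scheme

The scheme is superposition coding with Wyner's randomization, as in [13]. Fix $\delta>0$ and levels $0=\sigma_0\le\dots\le\sigma_K<P/M$. Put
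$$
C_k=\varphi(a_k\sigma_k)-\varphi(a_k\sigma_{k-1}),\qquad
E_k=\begin{cases}\varphi(a_e\sigma_k)-\varphi(a_e\sigma_{k-1}),&k\le J,\\0,&k>J.\end{cases}
$$

*1) Codebook generation and encoding.* Layer $k$ has codewords with i.i.d. $\mathcal{CN}(0,\sigma_k-\sigma_{k-1})$ entries. They are indexed by $W_k$, of rate $R_k<C_k-E_k$, and by a uniform dummy index $D_k$ of rate $\max\{E_k-\delta,0\}$. Layers with $\sigma_k=\sigma_{k-1}$ are omitted. The sender transmits the sum of the selected codewords.

*2) Decoding.* Receiver $k$ decodes layers $K,K-1,\dots,k$ in turn, treating the remaining layers as noise. For layer $j\ge k$ the available mutual information is $\varphi(a_k\sigma_j)-\varphi(a_k\sigma_{j-1})\ge C_j$. Hence the error probability, averaged over the codebooks $\mathcal C$, tends to zero.

*3) Secrecy analysis.* Write $W'=(W_1,\dots,W_J)$, $W''=(W_{J+1},\dots,W_K)$, $D=(D_1,\dots,D_J)$ and $O=(Y_e^n,H_e^n)$. Given all the messages, the eavesdropper can decode $D_J,\dots,D_1$ in turn. Fano's inequality then gives
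$$
I(D;O\mid W',W'',\mathcal C)\ge n\big(\varphi(a_e\sigma_J)-J\delta\big)-o(n).
$$
Subtracting the layers above $J$ and bounding the output entropy gives $I(W',D;O\mid W'',\mathcal C)\le n\varphi(a_e\sigma_J)$. Therefore
$$
I(W';O\mid W'',\mathcal C)\le nJ\delta+o(n).
$$
This quantity dominates each mutual information in (1).

By Markov's inequality and the law of large numbers, some codebook has small error probability, leakage at most $3nJ\delta+o(n)$, and average power at most $P$. Letting $\delta\to0$ and $\sigma_K\to P/M$ completes the proof of Theorem 1.

## IV. Fading Channels: The Entropy Power Inequality

### A. Main Results

Let $L=\min(M,N)$ and $\alpha=|M-N|$. We use the following standard description of $H$; see, e.g., [16].

**Fact 1.** The nonzero eigenvalues $\mathbf s=(s_1,\dots,s_L)$ of $HH^*$, listed in random order, have density proportional to
$$
\prod_{i<j}(s_i-s_j)^2\prod_is_i^\alpha e^{-s_i}.
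$$
Up to a rotation at the receiver, $H$ may be replaced by $\operatorname{diag}(\sqrt{s_1},\dots,\sqrt{s_L})\,V$. Here $V$ consists of $L$ rows of a Haar unitary matrix and is independent of $\mathbf s$.

Let $\rho$ be the density of $s_1$, and put
$$
r(z)=\frac z{1+z},\qquad \ell(z)=zr'(z)=r(z)\big(1-r(z)\big),
$$
$$
w(a)=E\,r(as_1),\qquad \Delta(a)=\varphi(a)-\Phi(a).
$$
Note that $aw'(a)=E\,\ell(as_1)>0$.

**Theorem 3.** For every profile, $\Delta(a)/w(a)$ is increasing in $a$. If $L=1$, then $\Delta'(a)/w'(a)$ is increasing as well.

Theorem 2 follows. For $\sigma>0$, rescaling the input and the gains reduces it to $\sigma=1$, and the case $\sigma=0$ is a limit. In part (a), $\Delta(b)\ge0$ implies $\Delta(a)\ge0$. In part (b), $\Delta(b)\ge\Delta(b_0)$ forces $\Delta'\ge0$ somewhere in $(b_0,b)$, and hence on $[b,\infty)$. Thus $\Delta(a)\ge\Delta(b_0)$.

### B. An MMSE Representation

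Let $\tilde X(t)=V(t)X(t)$, and let $\tau$ be an independent uniform index in $\{1,\dots,n\}$. For $\mathbf z=(z_1,\dots,z_L)$ and $b>0$, let $m(\mathbf z;b)$ be the MMSE of $\tilde X_1(\tau)$ given:

- $\tau$, $U$ and $V^n$;
- the observations $\sqrt{z_j}\,\tilde X_j(\tau)+Z_j$ for $j=1,\dots,L$, with independent $\mathcal{CN}(0,1)$ noises;
- the outputs and fading states at all times $t\ne\tau$, for a channel of average gain $b$.

Define
$$
G(\mathbf z;b)=(1+z_1)-(1+z_1)^2\,m(\mathbf z;b).
$$

**Lemma 2.** The function $G$ is increasing in $b$ and in each $z_j$, and is symmetric in $z_2,\dots,z_L$. It satisfies $|G|\le C(1+z_1)$ for a constant $C$. Moreover $\Delta(a)=\int_0^a\Delta'(b)\,db$, where
$$
b\,\Delta'(b)=L\,E\big[\ell(bs_1)\,G(b\mathbf s;b)\big]. \tag{6}
$$

*Proof.* For complex noise, the identity of [14] states that
$$
\frac d{db}I(S;\sqrt b\,S+Z)=E\big\|S-E[S\mid\sqrt b\,S+Z]\big\|^2
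$$
for any random vector $S$ of finite power. Apply it to the vector with entries $\sqrt{s_j(t)}\,\tilde X_j(t)$, conditionally on $U$ and the fading. The laws of $V$ and $\mathbf s$ are invariant under permutations of the $L$ components. This gives the symmetry of $G$, and also $\Phi'(b)=L\,E[s_1m(b\mathbf s;b)]$. Subtracting from $\varphi'(b)=L\,E[s_1/(1+bs_1)]$ gives (6).

The bound on $|G|$ holds because $m\le E\|X(\tau)\|^2$ and $m\le1/z_1$.

Raising $b$, or $z_j$ for $j\ge2$, improves the observations and lowers $m$. Raising $z_1$ by $\delta$ is equivalent to adding an independent observation at signal-to-noise ratio $\delta$. A linear correction of the previous estimate then has error $m/(1+\delta m)$. Hence $\Lambda=1/m-z_1\ge0$ is increasing in $z_1$, which is the single-crossing property of [15]. Finally,
$$
G=\frac{(1+z_1)(\Lambda-1)}{\Lambda+z_1}
$$
is increasing in $\Lambda$. For fixed $\Lambda$ its derivative in $z_1$ is $(\Lambda-1)^2/(\Lambda+z_1)^2\ge0$. When $m=0$, the formula is read as $G=1+z_1$. ∎

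### C. Proof of Theorem 3 for One Eigenvalue

Let $L=1$. By (6), $\Delta'(b)/w'(b)=E\,G(\zeta_b;b)$, where $\zeta_b$ has density proportional to $\ell(z)z^\alpha e^{-z/b}$. These densities have a monotone likelihood ratio, so $\zeta_b$ is stochastically increasing in $b$. Lemma 2 now shows that $\Delta'/w'$ is increasing.

The ratio $\Delta(a)/w(a)$ is the average of $\Delta'/w'$ over $(0,a)$ with weight $w'$. It is therefore increasing too.

### D. Proof of Theorem 3 in General

Fix $a>0$. It suffices to show that
$$
\frac{\Delta(a)}{w(a)}\le\frac{\Delta'(a)}{w'(a)}. \tag{7}
$$
The idea is to single out one eigenvalue and measure the others relative to it. Define
$$
g(z,x)=E\Big[G\Big(z,\,z\frac{s_2}{s_1},\dots,z\frac{s_L}{s_1};\,a\Big)\ \Big|\ s_1=x\Big].
$$

**Lemma 3.** The function $g(z,x)$ is increasing in $z$ and decreasing in $x$.

*Proof.* The first assertion follows from Lemma 2. For the second, sort the ratios $s_j/s_1$, $j\ge2$, as $y_2<\dots<y_L$. By Fact 1, their density given $s_1=x$ is proportional to
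$$
f_x(\mathbf y)=\prod_{2\le i<j\le L}\big(\max\{y_j-y_i,0\}\big)^2\ \prod_{j=2}^L(1-y_j)^2y_j^\alpha e^{-xy_j}.
$$
Each pair factor is a log-concave function of $y_j-y_i$, and the other factors depend on one coordinate. Hence
$$
f_x(\mathbf y\vee\mathbf y')f_x(\mathbf y\wedge\mathbf y')\ge f_x(\mathbf y)f_x(\mathbf y'),
$$
where $\vee$ and $\wedge$ are the coordinatewise maximum and minimum. Under any density with this property, increasing functions are nonnegatively correlated. This is the FKG inequality, in the form given in [17].

For $x<x'$, the ratio $f_x/f_{x'}=e^{(x'-x)\sum_jy_j}$ is increasing. So every bounded increasing function has a mean under $f_x$ at least as large as under $f_{x'}$. Apply this to $G(z,zy_2,\dots,zy_L;a)$. ∎

We also need a property of the marginal density $\rho$. It is proved in the Appendix.

**Lemma 4.** Let $s$ have density $\rho$. For every interval $I\subseteq(0,\infty)$ with left endpoint $z$,
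$$
\frac{E\big[(r(as)-r(az))\,\mathbf 1\{s\in I\}\big]}{E\,r(as)}\le\frac{E\big[\ell(as)\,\mathbf 1\{s\in I\}\big]}{E\,\ell(as)}. \tag{8}
$$

Introduce a random variable $\eta$ and a random pair $(\xi,\chi)$ with densities
$$
\frac{\rho(y)\,\ell(ay)}{E\,\ell(as_1)}\quad(y>0),\qquad\qquad
\frac{\rho(x)\,a\,r'(au)}{w(a)}\quad(0<u<x),
$$
respectively. Inequality (8) says exactly that
$$
\Pr\big([\xi,\chi]\subseteq I\big)\le\Pr(\eta\in I). \tag{9}
$$

By (6),
$$
\frac{\Delta'(a)}{w'(a)}=L\,E\,g(a\eta,\eta). \tag{10}
$$
Next integrate (6) over $b\in(0,a)$, using $G(\cdot\,;b)\le G(\cdot\,;a)$. The substitution $u=bs_1/a$ gives
$$
\frac{\Delta(a)}{w(a)}\le\frac L{w(a)}\,E\int_0^a\ell(bs_1)\,g(bs_1,s_1)\,\frac{db}b=L\,E\,g(a\xi,\chi). \tag{11}
$$
All these expectations are finite by the bound in Lemma 2.

Fix a real number $\gamma$ and let $\Omega=\{y>0:g(ay,y)>\gamma\}$. For every $y\in[\xi,\chi]$, Lemma 3 gives
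$$
g(a\xi,\chi)\le g(ay,\chi)\le g(ay,y).
$$
So if $g(a\xi,\chi)>\gamma$, the whole interval $[\xi,\chi]$ lies in one connected component of $\Omega$. That component has positive length, and there are at most countably many such components. Summing (9) over them,
$$
\Pr\big(g(a\xi,\chi)>\gamma\big)\le\Pr(\eta\in\Omega)=\Pr\big(g(a\eta,\eta)>\gamma\big).
$$
This holds for every $\gamma$, so $E\,g(a\xi,\chi)\le E\,g(a\eta,\eta)$. Together with (10) and (11) this proves (7), and hence Theorem 3. ∎

### E. Discussion

*Other fading laws.* For $M=N=1$, Section IV-C uses only that $\log|H|^2$ has a log-concave density and that $E|H|^2<\infty$. Theorem 1 therefore holds, for every $J$, when the single-antenna links are scaled copies of a Nakagami, Weibull or log-normal law.

*What remains open.* The case $J\ge2$ with $\min(M,N)\ge2$ is not covered. Theorem 2(b) for multiple eigenvalues would settle it, with no change to Section III.

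We also do not close the gap in [3] for a sender that knows the intended receivers' instantaneous gains. For a known gain $h$ and a unit-mean Rayleigh eavesdropper, the difference of the two mutual informations is
$$
\int_0^\infty\big(\mathbf 1\{z<h\}-e^{-z}\big)\operatorname{mmse}(z)\,dz.
$$
The weight is first positive and then negative. This is the reverse of the order in which single crossing favors Gaussian inputs.

## V. Conclusion

We determined the capacity region of the $K$-receiver Rayleigh fading broadcast channel with CSI only at the receivers, for any number of transmit antennas and any common number of receive antennas. We also determined the secrecy capacity region with one confidential message for the strongest receiver and, when either end of the links has a single antenna, with any number of confidential messages. Gaussian superposition is optimal in all these cases, because the equivalent Gaussian power of any code decreases with the average gain. Receivers with unequal numbers of antennas are a natural next problem.

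## Appendix: Proof of Lemma 4

Let $\pi_j$ be the monic orthogonal polynomials for the weight $\omega(s)=s^\alpha e^{-s}$, with $\pi_{-1}=0$.

**Fact 2** ([18, Chs. 3 and 5], [16]). The zeros of $\pi_L$ are positive and simple, and they strictly interlace with those of $\pi_{L-1}$. Moreover
$$
(s\omega\pi_j')'=-j\omega\pi_j,\qquad s\pi_j'=j\pi_j+j(j+\alpha)\pi_{j-1},
$$
$$
\pi_j=(s-2j+1-\alpha)\pi_{j-1}-(j-1)(j-1+\alpha)\pi_{j-2}.
$$
For a constant $C_0>0$ and all $s>0$, the Christoffel–Darboux formula gives
$$
\rho=C_0\,\omega\,(\pi_L'\pi_{L-1}-\pi_L\pi_{L-1}')>0.
$$

Put
$$
p(s)=s\rho(s),\qquad \beta(s)=-\frac{sp'(s)}{p(s)},\qquad F(z)=\Pr(s>z).
$$

*Step 1.* We show that
$$
E\big[z/s\mid s>z\big]\ge\frac{\beta(z)}{1+\beta(z)}\qquad\text{whenever }\beta(z)>0. \tag{12}
$$

The first identity of Fact 2 gives $p'=-C_0\,\omega\,\pi_L\pi_{L-1}$, a formula also found in [19]. Let $q=\pi_L/\pi_{L-1}$. Away from its poles, $q'>0$ and $\beta=q/q'$. In particular, $\beta>0$ implies $0<q<\infty$.

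With $c=\sqrt{L(L+\alpha)}$, the other two identities give
$$
\frac{s\pi_L'}{\pi_L}=L+\frac{c^2}q,\qquad \frac{s\pi_{L-1}'}{\pi_{L-1}}=s-L-\alpha-q.
$$
Subtracting, we find that wherever $\beta>0$,
$$
s+\frac s\beta=2L+\alpha+q+\frac{c^2}q\ \ge\ s_+:=2L+\alpha+2c.
$$
Equivalently,
$$
\frac{\beta(s)}{1+\beta(s)}\le\frac s{s_+}, \tag{13}
$$
with equality when $q(s)=c$.

Let $\lambda_1<\mu_1<\lambda_2<\dots<\mu_{L-1}<\lambda_L$ be the zeros of $\pi_L$ and $\pi_{L-1}$. On $(\lambda_L,\infty)$ the ratio $q$ increases from $0$ to $\infty$, so equality holds in (13) at some $s_*>\lambda_L$. On the same interval,
$$
\frac1{\beta(s)}=\frac1{s-\lambda_1}+\sum_{j=1}^{L-1}\frac{\lambda_{j+1}-\mu_j}{(s-\lambda_{j+1})(s-\mu_j)}
$$
is decreasing, so $\beta$ is increasing.

Suppose $z>\lambda_L$. Then $s^{\beta(z)}p(s)$ is decreasing for $s\ge z$. Hence the law of $s$ given $s>z$ is stochastically smaller than the law on $(z,\infty)$ with density proportional to $s^{-\beta(z)-1}$. Under the latter law, $z/s$ has mean $\beta(z)/(1+\beta(z))$. This proves (12) for $z>\lambda_L$.

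At $z=s_*$ we obtain $E[1/s\mid s>s_*]\ge1/s_+$. For $z\le s_*$ it follows that
$$
E[z/s\mid s>z]\ge z\,E[1/s\mid s>s_*]\ge z/s_+,
$$
and (13) completes the proof of (12).

*Step 2.* Define
$$
A(z)=\int_z^\infty\frac{p(s)}{s^2}\,ds,\qquad B(z)=\int_z^\infty\frac{F(s)}{s^2}\,ds.
$$
Integration by parts gives $F=z(A+B)$. Hence $E[z/s\mid s>z]=A/(A+B)$, and (12) says that $\beta\le A/B$. This inequality is trivial when $\beta\le0$. Now
$$
(FA-pB)'=\frac pz\,(\beta B-A)\le0,
$$
and $FA-pB$ vanishes at infinity. Thus $FA-pB\ge0$. Since $(A/B)'=(FA-pB)/(zB)^2$, the ratio $A/B$ is increasing. So for all $z'\ge z$,
$$
\frac{A(z')}{B(z')}\ge\frac{A(z)}{B(z)}\ge\frac{p(z)}{F(z)},
$$
that is,
$$
\int_{z'}^\infty\frac{F(z)p(s)-p(z)F(s)}{s^2}\,ds\ge0. \tag{14}
$$

*Step 3.* Define
$$
A_a(z)=E\big[\ell(as)\mathbf 1\{s>z\}\big]=\int_z^\infty\frac{a\,p(s)}{(1+as)^2}\,ds,
$$
$$
B_a(z)=E\big[(r(as)-r(az))\mathbf 1\{s>z\}\big]=\int_z^\infty\frac{a\,F(s)}{(1+as)^2}\,ds.
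$$
The function $as^2/(1+as)^2$ is positive and increasing. On $(z,\infty)$ it is therefore a nonnegative mixture of indicators $\mathbf 1\{s>z'\}$ with $z'\ge z$. By (14),
$$
F(z)A_a(z)-p(z)B_a(z)\ge0.
$$
This expression has the sign of $(A_a/B_a)'(z)$. Hence
$$
\frac{A_a(z)}{B_a(z)}\ge\frac{A_a(0)}{B_a(0)}=\frac{E\,\ell(as)}{E\,r(as)}=:\kappa,
$$
which is (8) for $I=(z,\infty)$.

*Step 4.* Let $I$ have endpoints $z$ and $z_1<\infty$. We must show that $\int_z^{z_1}h(s)\rho(s)\,ds\ge0$, where
$$
h(s)=\ell(as)-\kappa\big(r(as)-r(az)\big).
$$
As a function of $r(as)$, the quantity $h$ is concave, and it is nonnegative at $s=z$. So on $(z,\infty)$ it changes sign at most once, from positive to negative. Consequently the integral, viewed as a function of $z_1$, first increases and then decreases. It is zero at $z_1=z$ and, by Step 3, nonnegative at $z_1=\infty$. It is therefore nonnegative throughout. ∎
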